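\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\br}{{\bf R}}
\newcommand{\bc}{{\bf C}}
\newcommand{\bp}{{\bf P}}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sing}{\mathop{\rm Sing}\nolimits}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title{Symplectic Pinching and K\"ahler Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Small deformations of a compact K\"ahler manifold are K\"ahler, but the same is not true of singular spaces. We show that the smooth fibers of a proper morphism are K\"ahler near any fiber which satisfies a cohomological positivity condition. That fiber need not itself be K\"ahler, its singularities are unrestricted, and the base may have any dimension. The proof rests on a pinching theorem: a compact complex manifold is K\"ahler if it is tamed by a symplectic form whose $(2,0)$-part is pointwise smaller than a constant depending only on the dimension. In the case of normal crossings, our condition asks only for K\"ahler classes on the components which agree on the intersections.
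\end{abstract}

\tableofcontents

\section{Introduction}

Many compact complex manifolds are constructed by smoothing a singular space $Z$ assembled from simple pieces. One would like to decide, by inspecting $Z$, whether the manifolds so obtained are K\"ahler. If $Z$ is a K\"ahler manifold, the stability theorem of Kodaira and Spencer~\cite{KS} says that they are. Its proof uses a continuous family of elliptic operators on the fibers, which is no longer available when $Z$ is singular. In fact Moishezon~\cite{Mo} showed that small deformations of a singular K\"ahler space need not be K\"ahler. Bingener~\cite{Bi} proved that they are if $H^2(Z,\br)\to H^2(Z,\mathcal O_Z)$ is surjective, and Namikawa~\cite{Na} applied this to rational singularities. The surjectivity already fails for four general planes in $\bp^3$. For normal crossing fibers, limit mixed Hodge structures give criteria for the nearby fibers to satisfy the $\partial\db$-lemma~\cite{Fr,Chen}, but they do not produce a metric. This leaves the problem of extending the Kodaira--Spencer theorem to \emph{smoothings} of arbitrary singular spaces, and of finding the hypothesis on $Z$ under which it holds.

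We solve this problem with the following hypothesis. Say that a class $\alpha\in H^2(Z,\br)$ is \emph{positive} if its pullback to a resolution of each subvariety of $Z$ contains a K\"ahler current. On a manifold these are exactly the K\"ahler classes. In general, $\alpha$ is positive as soon as it becomes a K\"ahler class on the normalization of $Z$. We prove that \emph{if $f\colon X\to S$ is a proper morphism of complex spaces and the fiber $Z=f^{-1}(s_0)$ carries a positive class, then all fibers near $s_0$ belong to Fujiki's class $\cC$, and those which are smooth are K\"ahler} (Corollary~\ref{fibers.c}). Nothing is assumed about $S$, about flatness, or about the singularities of $X$ and $Z$. Indeed the morphism plays no role, since Theorem~\ref{stability.t} gives the same conclusion for every compact analytic subset of a suitable neighborhood of $Z$. It would not be enough to assume that $Z$ is in $\cC$, by the examples of Campana~\cite{Ca} and LeBrun--Poon~\cite{LP}, or that its components are projective, as degenerations of Hopf surfaces show~\cite{Pe}.

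As a fiber approaches $Z$, one loses control of its curvature and of the spectrum of its Laplacian. We therefore need a criterion in which these quantities do not appear. Call a closed real $2$-form
\[
\Omega=\omega+\theta+\bar\theta,\qquad \omega\text{ of type }(1,1),\quad \theta\text{ of type }(2,0),
\]
\emph{$\delta$-pinched} if $\omega>0$ and $|\theta|_\omega<\delta$ everywhere. Theorem~\ref{pinch.t} asserts that \emph{there is a number $\delta_n>0$, depending only on $n$, such that every compact complex $n$-fold with a $\delta_n$-pinched form is K\"ahler.} Without the bound on $\theta$ this is the question of Li--Zhang~\cite{LZ} and Streets--Tian~\cite{ST}, whether a compact complex manifold tamed by a symplectic form is K\"ahler; it has a positive answer for surfaces. We settle the pinched case of that question in all dimensions, but not the general case.

The proof of the pinching theorem has two steps. In Section~\ref{hodge.s} we establish a Hodge decomposition for the class of $\Omega$. We integrate by parts only against powers of the closed form $\Omega$, so that no derivative of $\omega$ enters the estimates. This use of the Hodge--Riemann relations is in the spirit of the work of Buchdahl~\cite{Bu} and Donaldson~\cite{Do} in real dimension four. In Section~\ref{pinch.s} we show by a continuity argument that the $(1,1)$-component of the class is K\"ahler. Here we follow the induction over subvarieties of Demailly and P\u aun~\cite{DP}. We obtain K\"ahler currents by Chiose's method~\cite{Ch} of combining Lamari's duality lemma with a Monge--Amp\`ere equation, in the form given to it by Popovici~\cite{Po}.

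In Section~\ref{nbhd.s} we represent a positive class by a $\delta$-pinched form near $Z$, for every $\delta>0$. Forms given on adjacent strata of $Z$ differ by an exact form, but in general not by $\partial\db$ of a function. We interpolate between them along a long logarithmic neck, and the error this causes tends to zero as the neck grows.

Section~\ref{nc.s} makes the result explicit for normal crossings. There a positive class exists if and only if the components have K\"ahler classes which agree on the intersections, a transcendental analog of the non-archimedean K\"ahler condition of Kontsevich and Tschinkel (see~\cite{Yu}). We find that this condition is open among such fibers, and give an example showing that it is strictly weaker than being K\"ahler.

\section{Analytic preliminaries}

This section fixes our terminology, states the results that we quote, and proves the gluing statements used in Sections~\ref{pinch.s} and~\ref{nbhd.s}.

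\subsection{Notation and conventions}

Complex spaces are Hausdorff and countable at infinity. All spaces, including fibers, are given their reduced structure. A \emph{subvariety} is a compact irreducible analytic subset of positive dimension. A compact space is in the class $\cC$ if its irreducible components are bimeromorphic to K\"ahler manifolds. We normalize $d^c$ so that $dd^c=i\partial\db$, and identify Hermitian metrics with positive $(1,1)$-forms.

{\bf Pinching.} Let $\Omega=\omega+\theta+\bar\theta$ be a real $2$-form on a complex manifold $M$, and let $T$ be a subspace of a holomorphic tangent space $T_xM$. We say that $\Omega$ \emph{satisfies $(P_\delta)$ on $T$} if $\omega$ is positive on $T$ and $|\theta(v,w)|<\delta$ for all $\omega$-unit vectors $v,w\in T$. The form is \emph{$\delta$-pinched} if it is closed and satisfies $(P_\delta)$ on every $T_xM$. If $\omega$ is replaced by $\omega'\ge\kappa\omega$, with $\kappa>0$, then $(P_\delta)$ is replaced by $(P_{\delta/\kappa})$.

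{\bf Resolutions.} On a complex space $X$, we denote by $\omega_X$ a Hermitian form, obtained by patching the Euclidean forms of local embeddings. Only its pullbacks to manifolds will be used. After $X$ is replaced by a relatively compact open subset, it has a resolution $\pi\colon M\to X$ which is a finite composite of blowups with centers over $\Sing X$~\cite{BM}. Every resolution of a compact space is dominated by one which is a composite of blowups with nowhere dense centers~\cite{Hi}. For such a \emph{resolution by blowing up}, there is an effective divisor $E$, lying over the centers, with $-E$ relatively ample. Hence there is a smooth closed form $\Theta$ such that
\begin{equation}\label{blowup.e}
[E]=\Theta+dd^c\psi_E,\qquad \pi^*\omega_X-\ep\Theta>0,\qquad \pi^*\omega_X-\ep\Theta\ge\tfrac12\pi^*\omega_X
\end{equation}
for a quasi-plurisubharmonic (quasi-psh) function $\psi_E$ and all small $\ep>0$. In particular, suppose that $\Omega$ is $\delta$-pinched and that $g\colon\tilde V\to V$ is a resolution by blowing up of a subvariety. Then
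\begin{equation}\label{restrict.e}
g^*\Omega-\ep\Theta\ \text{ is $2\delta$-pinched on $\tilde V$ for small }\ep>0.
\end{equation}

{\bf Defining functions.} For a compact analytic subset $Z$ of a manifold $M$, put $r_Z=\sum_a\rho_a^2\sum_j|h_{aj}|^2$. Here the $h_{aj}$ generate the ideal of $Z$ on the members of a locally finite cover of $M$, and the $\rho_a^2$ form a subordinate partition of unity. The function $\log r_Z$ is quasi-psh~\cite[Lemma 2.1]{DP}. At points of $Z$ we have $dd^cr_Z=\sum\rho_a^2\,i\,dh_{aj}\wedge d\bar h_{aj}\ge0$, and at a smooth point $x$ of $Z$ the kernel of this form is $T_xZ$.

{\bf Quoted results.} Let $Y$ be a compact connected complex $n$-fold, $\omega_Y$ a Hermitian metric, and $\chi$ a smooth real $(1,1)$-form, \emph{not necessarily closed}. A Hermitian metric $\gamma$ is \emph{Gauduchon} if $dd^c\gamma^{n-1}=0$.

\begin{theorem}[Demailly {\cite{De}, \cite[Theorem 3.2]{DP}}]\label{reg.t}
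If $\chi+dd^c\psi\ge\omega_Y$ for a quasi-psh function $\psi$, then $\chi+dd^c\psi'\ge\frac12\omega_Y$ for a quasi-psh function $\psi'$ which is smooth outside a nowhere dense analytic subset.
\end{theorem}

\begin{theorem}[Lamari {\cite[Lemme 3.3]{La}}]\label{lamari.t}
If $\int_Y\chi\wedge\gamma^{n-1}\ge0$ for every Gauduchon metric $\gamma$, then $\chi+dd^c\psi\ge0$ for a quasi-psh function $\psi$.
\end{theorem}

\begin{theorem}[Tosatti and Weinkove \cite{TW}]\label{ma.t}
If $\chi>0$ and $\mu$ is a smooth positive volume form, there are a smooth function $\phi$ and a constant $b>0$ such that $\chi+dd^c\phi>0$ and $(\chi+dd^c\phi)^n=b\mu$.
\end{theorem}

\subsection{Big forms and positive classes}

We call a smooth real $(1,1)$-form $\chi$ on a compact manifold \emph{ample} if $\chi+dd^c\phi>0$ for a smooth function $\phi$. We call it \emph{big} if $\chi+dd^c\psi$ dominates a Hermitian metric for a quasi-psh function $\psi$. A class in $H^2(Y,\br)$ is \emph{big} if it is represented by a closed big form, that is, if it contains a K\"ahler current.

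Let $p\colon Y'\to Y$ be a generically finite surjection of compact connected manifolds. A form or class on $Y$ is big if its pullback is, as one sees by taking direct images of currents. Together with~(\ref{blowup.e}), this shows that $g^*\omega_X$ is big for every resolution $g\colon\tilde V\to V$ of a subvariety of a complex space $X$. It follows that bigness is also preserved by bimeromorphic pullback. We may thus say that a form or class is \emph{big on $V$} if its pullback to one, or equivalently every, resolution of $V$ is big.

\begin{definition}
Let $Z$ be a compact complex space. A class $\alpha\in H^2(Z,\br)$ is \emph{positive} if it is big on every subvariety of $Z$.
\end{definition}

\begin{remark}\label{positive.r}
A K\"ahler form on $Z$ is given by smooth strictly psh local potentials whose differences are real parts of holomorphic functions. Its class is positive, since the form dominates a multiple of $\omega_Z$. More generally, $\alpha$ is positive if $\nu^*\alpha$ is a K\"ahler class for a finite surjection $\nu\colon\tilde Z\to Z$, because each subvariety of $Z$ is the image of a subvariety of $\tilde Z$.
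\end{remark}

We shall twice argue by induction on the dimension of $Z$. The next two lemmas prepare the inductive step.

\begin{lemma}\label{stratum.l}
Let $Z$ be a compact analytic subset of dimension $d\ge1$ in a complex manifold $M$. Let $g\colon Y\to Z$ be the disjoint union of resolutions of its $d$-dimensional components, and let $\chi_0,\dots,\chi_k$ be big forms on $Y$. Then there is an analytic subset $Z'\subset Z$ of dimension less than $d$ with the following properties.
\begin{enumerate}
\item The set $Z^\circ=Z\setminus Z'$ is a manifold, and $g$ maps $Y^\circ=g^{-1}(Z^\circ)$ isomorphically onto it.
\item There are a Hermitian metric $\omega_Y$ on $Y$ and smooth functions $\psi_j$ on $Y^\circ$ such that $\chi_j+dd^c\psi_j\ge\omega_Y$ and all the sets $\{\psi_j\ge-L\}$ are compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose potentials for the $\chi_j$ by Theorem~\ref{reg.t}. Let $Z'$ be the union of $\Sing Z$, the components of smaller dimension, the image of the exceptional locus of $g$, and the images of the analytic sets on which the potentials are singular. Now add to each potential a small positive multiple of $g^*\log r_{Z'}$.
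\end{proof}

\begin{lemma}\label{thicken.l}
With $Z'\subset Z\subset M$ as above, let $\Omega$ be a real $2$-form defined near $Z$. Suppose that it satisfies $(P_\delta)$ on $T_xM$ for $x\in Z'$ and on $T_xZ$ for $x\in Z^\circ$. Then for large $K$, the form $\Omega+K\,dd^cr_Z$ satisfies $(P_\delta)$ on $T_xM$ for all $x$ in a neighborhood of $Z$.
\end{lemma}

\begin{proof}
The condition is open, so it suffices to treat $x\in Z$, where $q=dd^cr_Z\ge0$. On an open neighborhood $N$ of $Z'$ in $Z$ it holds for every $K\ge0$. Over the compact set $Z\setminus N$, use a fixed metric to decompose a vector $v$ into its tangential and normal parts $v'$ and $v''$. There are positive constants $a$ and $b$ such that
\[
(\omega+Kq)(v)\ge a|v'|^2+(aK-b)|v''|^2 .
\]
Thus $\omega+Kq$ is positive for large $K$. As $K\to\infty$, its unit vectors remain bounded and accumulate only at tangent vectors to $Z$ of $\omega$-length at most one. By compactness, $|\theta(v,w)|<\delta$ for all such unit vectors once $K$ is large.
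\end{proof}

For closed forms the following criterion goes back to P\u aun~\cite{Pa}; see also~\cite[Proposition 3.3]{DP}. We give the argument because we need it without that assumption.

\begin{proposition}\label{paun.p}
A smooth real $(1,1)$-form $\chi$ on a compact complex manifold $M$ is ample if it is big on every subvariety of $M$.
\end{proposition}

\begin{proof}
We show by induction on $\dim Z$ that near each compact analytic subset $Z$ there is a smooth $\phi$ with $\chi+dd^c\phi>0$. This is clear for finite sets. In general, apply Lemma~\ref{stratum.l} to $g^*\chi$ to obtain $Z'$ and a function $\psi$ on $Z^\circ$. By induction there is a solution $\phi'$ near the closure of a neighborhood $U$ of $Z'$. Subtracting a constant, we arrange that $\phi'<\psi-1$ on $Z\cap\partial U$.

Let $u$ be the regularized maximum of $\phi'$ and $\psi$ on $Z^\circ\cap U$, and let $u=\psi$ on the rest of $Z^\circ$. Then $u$ is smooth, $\chi+dd^cu>0$ on $Z^\circ$, and $u=\phi'$ near $Z'$. Extend $u$ to a smooth function on $M$ which equals $\phi'$ near $Z'$, and apply Lemma~\ref{thicken.l} to $\chi+dd^cu$.
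\end{proof}

\section{Hodge theory of pinched forms}\label{hodge.s}

Throughout this section, $X$ is a compact connected complex manifold of dimension $n\ge2$, and $\Omega=\omega+\theta+\bar\theta$ is $\delta$-pinched. Pointwise norms $|\ |$, $L^2$-norms $\|\ \|$, adjoints, and the contraction $\Lambda$ are those of $\omega$. The letter $C$ and the symbol $O(\ )$ denote bounds which depend only on $n$. \emph{We assume that $\delta$ is smaller than a positive constant depending only on $n$}, which is decreased finitely many times. We use repeatedly that $\Omega^k$ is closed and that $\Omega^k=\omega^k+O(\delta)$ pointwise.

\subsection{Integral inequalities}

\begin{lemma}\label{hr.l}
The following estimates hold.
\begin{enumerate}
\item If $v$ is a smooth complex function, then $\|dv\|\le C\|\partial v\|$.
\item If $\xi$ is a $(1,0)$-form with $d\xi\wedge\Omega^{n-1}=0$, then $\|d\xi\|\le C\|\partial\xi\|$.
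\item If $a$ is an exact form of type $(2,1)$, then $\|a\|\le C\|a\wedge\omega^{n-2}\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\beta$ is an exact $k$-form with $k\le n$, then $\int\beta\wedge\bar\beta\wedge\Omega^{n-k}=0$, and so
\begin{equation}\label{stokes.e}
\Big|\int_X\beta\wedge\bar\beta\wedge\omega^{n-k}\Big|\le C\delta\|\beta\|^2 .
\end{equation}
We evaluate the integral by the pointwise Hodge--Riemann relations, ignoring nonzero factors which depend only on $n$.

For $\beta=dv$ it is $\|\partial v\|^2-\|\db v\|^2$, which gives (1). For $\beta=d\xi$ it is
\[
\|\partial\xi\|^2-\|\db\xi\|^2+\|\Lambda\db\xi\|^2 .
\]
The hypothesis of (2) implies that $|\Lambda\db\xi|\le C\delta|d\xi|$, and (2) follows.

Statement (3) is trivial if $n=2$. Otherwise write $a=a_0+\omega\wedge a_1$ with $a_0$ primitive, so that $a\wedge\omega^{n-2}=a_1\wedge\omega^{n-1}$. The two summands are orthogonal for the pairing in~(\ref{stokes.e}), and this pairing is definite on primitive $(2,1)$-forms. Hence $\|a_0\|^2\le C\|a_1\|^2+C\delta\|a\|^2$, which gives (3).
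\end{proof}

\begin{lemma}\label{gauge.l}
For every $(1,0)$-form $\xi$ there is a smooth complex function $u$ such that $d(\xi+\partial u)\wedge\Omega^{n-1}=0$. If $\partial\xi=0$, then $\xi+\partial u$ is closed.
\end{lemma}

\begin{proof}
The operator $u\mapsto dd^cu\wedge\Omega^{n-1}/\Omega^n$ is a real scalar elliptic operator of second order, so it has index zero. By the maximum principle its kernel consists of the constants. Its image lies in the hyperplane of functions with integral zero against $\Omega^n$, and therefore equals that hyperplane. The first claim follows, since $d\partial u=i\,dd^cu$ and $\int d\xi\wedge\Omega^{n-1}=0$. The second follows from Lemma~\ref{hr.l}(2).
\end{proof}

\subsection{Closed representatives in degree two}

\begin{proposition}\label{estimate.p}
Let $\tau=\sigma+\partial\xi$, where $\sigma$ is a closed $(2,0)$-form and $\xi$ is a $(1,0)$-form. Then $\|\sigma\|\le2\|\tau\|$. In particular, a closed $(2,0)$-form which is $\partial$-exact is zero.
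\end{proposition}

\begin{proof}
By Lemmas~\ref{gauge.l} and~\ref{hr.l}(2), we may assume that $\|d\xi\|\le C\|\partial\xi\|$. Since $\int d\xi\wedge\bar\sigma\wedge\Omega^{n-2}=0$, we have
\[
|\langle\partial\xi,\sigma\rangle|\le C\delta\|d\xi\|\,\|\sigma\|\le\tfrac12\|\partial\xi\|\,\|\sigma\| .
\]
Thus $\|\tau\|^2\ge\|\sigma\|^2-\|\sigma\|\,\|\partial\xi\|+\|\partial\xi\|^2\ge\frac34\|\sigma\|^2$.
\end{proof}

\begin{theorem}\label{hodge.t}
Every $(2,0)$-form $\tau$ with $\partial\tau=0$ can be written as $\sigma+\partial\xi$, where $\sigma$ is a closed $(2,0)$-form.
\end{theorem}

\begin{proof}
For a $(2,1)$-form $a$ and a function $v$, let $B(a,v)$ be the component of type $(n,n-1)$ of
\[
i(n-1)\,a\wedge\Omega^{n-2}+dv\wedge\Omega^{n-1}.
\]

\begin{lemma}\label{vanish.l}
If $a$ is exact and $B(a,v)=0$, then $a=0$ and $v$ is constant.
\end{lemma}

\begin{proof}
Put $m=\|a\|+\|dv\|$. The hypothesis gives
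\begin{equation}\label{approx.e}
\|\,i(n-1)\,a\wedge\omega^{n-2}+\partial v\wedge\omega^{n-1}\|\le C\delta m .
\end{equation}
Multiply the form on the left by $d\bar v$ and integrate. Since $\int a\wedge\Omega^{n-2}\wedge d\bar v=0$, we obtain $\|\partial v\|^2\le C\delta m\|dv\|$. Lemma~\ref{hr.l}(1) now shows that $\|dv\|\le C\delta m$. Then~(\ref{approx.e}) and Lemma~\ref{hr.l}(3) show that $\|a\|\le C\delta m$. Hence $m\le C\delta m$, and $m=0$.
\end{proof}

Consider the second order operator
\[
P\xi=B(d\partial\xi,\partial^*\xi)
\]
from $(1,0)$-forms to $(n,n-1)$-forms. For the flat K\"ahler form on $\bc^n$ we have $\partial^*\partial\xi=i\Lambda\db\partial\xi$ and $(n-1)\,a\wedge\omega^{n-2}=\Lambda a\wedge\omega^{n-1}$. In that case, therefore, $P\xi=\Delta_\partial\xi\wedge\omega^{n-1}$. In general the principal symbol of $P$ at a point depends only on the value of $\Omega$ there, so on unit covectors it differs by $O(\delta)$ from that of $\xi\mapsto\Delta_\partial\xi\wedge\omega^{n-1}$. The segment joining these two operators consists of elliptic operators, and so $P$ has index zero.

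Let $q$ be the dimension of the space $H^{1,0}_\partial(X)$ of $\partial$-closed $(1,0)$-forms modulo $\partial$-exact ones. If $P\xi=0$, the lemma shows that $\partial\xi$ is closed and that $\partial^*\xi$ is constant. Then $\partial\xi=0$ by Proposition~\ref{estimate.p}, and $\partial^*\xi=0$ because it is orthogonal to the constants. Thus $\ker P$ injects into $H^{1,0}_\partial(X)$, and the image of $P$ has codimension at most $q$.

On the other hand, if $a$ is exact, Stokes' theorem places $B(a,v)$ in the space
\[
H=\Big\{\beta:\int_X\beta\wedge\bar h=0\text{ for every closed $(1,0)$-form }h\Big\}.
\]
By Lemma~\ref{gauge.l} the closed $(1,0)$-forms map onto $H^{1,0}_\partial(X)$, so $H$ has codimension at least $q$. It follows that the image of $P$ is $H$.

Finally, $d\tau$ is exact and of type $(2,1)$, so $B(d\tau,0)=P\xi$ for some $\xi$. Lemma~\ref{vanish.l}, applied to $a=d(\tau-\partial\xi)$ and $v=-\partial^*\xi$, shows that $\tau-\partial\xi$ is closed.
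\end{proof}

\section{Pinching and K\"ahler metrics}\label{pinch.s}

\subsection{The pinching theorem}

Let $\Omega=\omega+\theta+\bar\theta$ be a $\delta$-pinched form on a compact connected $n$-fold $X$, with $\delta$ small. Since $d\Omega=0$, we have $\partial\theta=0$. By Theorem~\ref{hodge.t}, or trivially if $n=1$, we can write $\theta=\sigma+\partial\xi$ with $\sigma$ a closed $(2,0)$-form. For any such decomposition,
\begin{equation}\label{A.e}
A=\Omega-\sigma-\bar\sigma-d(\xi+\bar\xi)
\end{equation}
is a closed real $(1,1)$-form. We have no pointwise control of $A$.

\begin{theorem}\label{pinch.t}
There are constants $\delta_1\ge\delta_2\ge\cdots$, all positive, with the following property. If a compact connected complex $n$-fold $X$ carries a $\delta_n$-pinched form $\Omega$, then $X$ is K\"ahler, and the $(1,1)$-component of $[\Omega]$ is a K\"ahler class. More precisely, for every $A$ as in~(\ref{A.e}), the form $A-c_n\omega$ is ample, where $c_n=2^{-n-3}$.
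\end{theorem}

The last assertion implies the others. Indeed, it shows that $[A]$ is a K\"ahler class, and then $[\Omega]=[A]+[\sigma]+[\bar\sigma]$ is the Hodge decomposition. To prove it we set $c=c_n$ and
\[
\chi_s=(1-s)\omega+sA-c\omega,\qquad I=\{s\in[0,1]:\chi_s\text{ is ample}\}.
\]
The set $I$ is convex, is open in $[0,1]$, and contains $0$. We must show that it is closed.

\subsection{Volume estimates}

In this subsection $n\ge2$, and $\delta$ is smaller than a constant depending only on $n$. Although $\chi_s$ is not closed, the term $c\omega$ which we have set aside lets us compare its Monge--Amp\`ere masses with intersection numbers. Put $v=\int_X\Omega^n>0$.

\begin{lemma}\label{volume.l}
Let $s\in I$, and let $\phi$ be any smooth function with $\chi=\chi_s+dd^c\phi>0$. Then
\[
\int_X\chi^n\ge\frac v4,\qquad n\int_X\chi^{n-1}\wedge\omega\le2^{n+1}v .
\]
\end{lemma}

\begin{proof}
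For $k=1,2$, consider the closed form
\[
\Omega_k=(k-s)\Omega+sA+dd^c\phi .
\]
Its $(2,0)$-part is $(k-s)\theta$, and its $(1,1)$-part is $\omega_k=\chi+(c+k-1)\omega\ge c\omega$. Thus it is $(2\delta/c)$-pinched, and Section~\ref{hodge.s} applies to it. Its class is $k[\Omega]-s[\sigma+\bar\sigma]$. Hence $v_k(s)=\int\Omega_k^n$ is a polynomial in $s$, independent of $\phi$, and
\[
\int_X\omega_k^n=(1+O(\delta))\,v_k(s).
\]
Apply Proposition~\ref{estimate.p}, with $\Omega_k$ in place of $\Omega$, to the decomposition $\theta=\sigma+\partial\xi$. With norms taken for $\omega_k$, it gives $\|\sigma\|\le2\|\theta\|\le C\delta\,v_k(s)^{1/2}$. By the Cauchy--Schwarz inequality,
\[
|v_k'(s)|=n\Big|\int_X(\sigma+\bar\sigma)\wedge\Omega_k^{n-1}\Big|\le C\delta\,v_k(s).
\]
This holds at every point of the interval $I$, and $v_k(0)=k^nv$. Therefore $v_k(s)=(1+O(\delta))k^nv$, and for small $\delta$,
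\[
\int_X\omega_1^n\ge\frac v2,\qquad n\int_X\omega_1^{n-1}\wedge\omega\le\int_X(\omega_1+\omega)^n=\int_X\omega_2^n\le2^{n+1}v .
\]
The second assertion of the lemma follows because $\chi\le\omega_1$. The first follows from the pointwise inequality $\chi^n\ge\omega_1^n-nc\,\omega_1^{n-1}\wedge\omega$ and the equality $2^{n+1}c=1/4$.
\end{proof}

\begin{proposition}\label{big.p}
The form $\chi_s$ is big for every $s$ in the closure of $I$.
\end{proposition}

\begin{proof}
We argue as in~\cite{Po}. Let $s\in I$ and let $\gamma$ be a Gauduchon metric. By Theorem~\ref{ma.t} there is a positive form $\chi=\chi_s+dd^c\phi$ with $\chi^n=b\,\omega\wedge\gamma^{n-1}$ for a constant $b>0$. The inequality $\omega\le(\mathop{\rm tr}_\chi\omega)\chi$ gives the following inequality between products of volume forms:
\[
(\chi\wedge\gamma^{n-1})\,(n\chi^{n-1}\wedge\omega)\ge(\omega\wedge\gamma^{n-1})\,\chi^n=b\,(\omega\wedge\gamma^{n-1})^2 .
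\]
Taking square roots and applying the Cauchy--Schwarz inequality, we find that
\[
\int_X\chi\wedge\gamma^{n-1}\cdot n\int_X\chi^{n-1}\wedge\omega\ \ge\ b\Big(\int_X\omega\wedge\gamma^{n-1}\Big)^2=\int_X\chi^n\cdot\int_X\omega\wedge\gamma^{n-1}.
\]
Since $dd^c\gamma^{n-1}=0$, Lemma~\ref{volume.l} yields
\[
\int_X(\chi_s-c\omega)\wedge\gamma^{n-1}\ge0 .
\]
This inequality no longer involves $\phi$, so it persists on the closure of $I$. The proposition follows from Theorem~\ref{lamari.t}.
\end{proof}

\subsection{Proof of the pinching theorem}

We use induction on $n$. If $n=1$, the form $A-c_1\omega$ has integral $(1-c_1)\int\omega>0$, so it is ample, and we can take $\delta_1=1$. For $n\ge2$, choose $\delta_n\le\delta_{n-1}/2$ small enough for the preceding results to apply.

Let $V\subset X$ be a subvariety of dimension $m<n$, and let $g\colon\tilde V\to V$ be a resolution by blowing up. By~(\ref{restrict.e}), the form $g^*\Omega-\ep\Theta$ is $\delta_m$-pinched for small $\ep$. Its $(2,0)$-part is $g^*\sigma+\partial g^*\xi$, and the corresponding form~(\ref{A.e}) is $g^*A-\ep\Theta$. By induction,
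\[
g^*(A-c_m\omega)-(1-c_m)\ep\Theta
\]
is ample. Since $\Theta+dd^c\psi_E\ge0$ and $c_m\ge c$, the form $A-c\omega$ is big on $V$. So is $\omega$, and hence so is
\[
\chi_s=(1-s)(1-c)\omega+s(A-c\omega)
\]
for every $s\in[0,1]$.

If $s$ lies in the closure of $I$, then $\chi_s$ is also big on $X$, by Proposition~\ref{big.p}. It is therefore ample, by Proposition~\ref{paun.p}. Thus $I$ is closed, $I=[0,1]$, and $\chi_1=A-c\omega$ is ample. \qed

\section{Neighborhoods of singular fibers}\label{nbhd.s}

\subsection{Construction of pinched forms}

\begin{proposition}\label{construct.p}
Let $Z$ be a compact analytic subset of a complex manifold $M$, and let $\alpha\in H^2(M,\br)$ restrict to a positive class on $Z$. Then for every $\delta>0$, there is a neighborhood of $Z$ on which $\alpha$ is represented by a $\delta$-pinched form.
\end{proposition}

\begin{proof}
Fix a closed real form $\Xi$ representing $\alpha$ and a Hermitian metric $\omega_M$. We use induction on $\dim Z$; for a finite set, the Poincar\'e lemma suffices. Let $g\colon Y\to Z$ be as in Lemma~\ref{stratum.l}. By hypothesis there is a real $1$-form $\mu$ on $Y$ such that $\chi_1=g^*\Xi+d\mu$ is a big $(1,1)$-form. Apply that lemma to $\chi_0=g^*\omega_M$ and $\chi_1$, obtaining $Z'$, $\psi_0$, $\psi_1$, and $\omega_Y$.

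Put $\delta'=\delta/3$. By induction there is a $\delta'$-pinched form
\[
\Omega'=\Xi+d\lambda'=\omega'+\theta'+\bar\theta'
\]
near the closure of a relatively compact neighborhood $U'$ of $Z'$. Choose $\ep\in(0,1/2)$ so small that $\ep\omega_M\le\omega'/2$ on $U'$ and $\ep g^*\omega_M\le\omega_Y/2$ on $Y$. Then
\[
T=\chi_1+dd^c(\psi_1+\ep\psi_0)\ge\ep\omega_Y\quad\text{on }Y^\circ .
\]
On $N=Y^\circ\cap g^{-1}(U')$, put $R=g^*\Omega'+\ep\,dd^c\psi_0$ and $\beta=\mu-g^*\lambda'$. We have
\begin{equation}\label{RT.e}
R^{1,1}\ge\tfrac12g^*\omega'+\ep\omega_Y,\qquad T=R+d\beta+dd^c\psi_1,
\end{equation}
and $\beta$ is bounded with respect to $\omega_Y$. As we approach $Z'$, we shall pass first from $T$ to $R$ and then from $R$ to $g^*\Omega'$.

Take $L$ so large that $\{\psi_1\le-L+1\}\subset N$. Choose a smooth convex function $F$ on $\br$ with
\[
F'=0\text{ on }(-\infty,-2L],\qquad F'=1\text{ on }[-L,\infty),\qquad F''\le2/L .
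\]
Next choose a smooth convex function $G$, constant near $-\infty$, with $0\le G'\le1$ and with $G'(\psi_0)=1$ near the compact set $\{\psi_1\ge-2L\}$. On $N$ define
\[
\lambda=g^*\lambda'+\ep\,d^cG(\psi_0)+F'(\psi_1)\beta+d^cF(\psi_1).
\]
Where $\psi_1\ge-L$ this is $\mu+d^c(\psi_1+\ep\psi_0)$, and we use the latter formula to extend $\lambda$ to $Y^\circ$. Near $g^{-1}(Z')$ we have $\lambda=g^*\lambda'$. We claim that $\Omega=g^*\Xi+d\lambda$ is $\delta$-pinched on $Y^\circ$ if $L$ is large.

Where $\psi_1\ge-L$, the form $\Omega$ is $T$, which is positive of type $(1,1)$. Where $\psi_1\le-2L$, its $(2,0)$-part is $g^*\theta'$, and its $(1,1)$-part is
\[
g^*\omega'+\ep G'dd^c\psi_0+\ep G''i\partial\psi_0\wedge\db\psi_0\ge g^*\omega'-\ep g^*\omega_M\ge\tfrac12g^*\omega' .
\]
Thus $\Omega$ satisfies $(P_{2\delta'})$ there. On the remaining region, (\ref{RT.e}) gives
\[
\Omega=\big[(1-F')R+F'T+F''\,i\partial\psi_1\wedge\db\psi_1\big]+F''\,d\psi_1\wedge\beta .
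\]
The form in brackets has $(2,0)$-part $(1-F')g^*\theta'$, and its $(1,1)$-part $h$ satisfies
\[
h\ge\tfrac12(1-F')g^*\omega'+\ep\omega_Y+F''\,i\partial\psi_1\wedge\db\psi_1 .
\]
Hence the form in brackets satisfies $(P_{2\delta'})$. The same inequality shows that $\beta$ and $\sqrt{F''}\,d\psi_1$ have $h$-norms bounded independently of $L$. Therefore
\[
|F''\,d\psi_1\wedge\beta|_h\le\text{const}\cdot\sqrt{F''}\le\text{const}\cdot L^{-1/2},
\]
which proves the claim.

Identify $Y^\circ$ with $Z^\circ$. Since $\lambda$ agrees with $\lambda'$ outside a compact subset of $Z^\circ$, it extends to a smooth real $1$-form $\tilde\lambda$ on $M$ which equals $\lambda'$ near $Z'$. Lemma~\ref{thicken.l} shows that $\Xi+d\tilde\lambda+K\,dd^cr_Z$ is $\delta$-pinched near $Z$ for large $K$.
\end{proof}

\subsection{The stability theorem}

Recall that a cohomology class on a compact analytic subset extends to a neighborhood. There is thus no loss in assuming below that $\alpha$ is defined on the ambient space.

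\begin{theorem}\label{stability.t}
Let $Z$ be a compact analytic subset of a complex space $X$, and let $\alpha\in H^2(X,\br)$ restrict to a positive class on $Z$. Then $Z$ has an open neighborhood $U$ with the following properties.
\begin{enumerate}
\item Every subvariety $V\subset U$ has a K\"ahler resolution, on which the $(1,1)$-component of the pullback of $\alpha$ is big.
\item Every compact complex submanifold $V\subset U$ is K\"ahler, and the $(1,1)$-component of $\alpha|_V$ is a K\"ahler class.
\end{enumerate}
\end{theorem}

\begin{proof}
Shrinking $X$, we may assume that it has finite dimension $n$ and has a resolution $\pi\colon M\to X$ by blowing up, with $E$ and $\Theta$ as in~(\ref{blowup.e}) and with $E$ lying over $\Sing X$. Fix $\ep_0>0$ such that $\omega_M=\pi^*\omega_X-\ep_0\Theta$ is positive.

\begin{lemma}
For small $\ep>0$, the class $\alpha_\ep=\pi^*\alpha-\ep[\Theta]$ is positive on $\pi^{-1}(Z)$.
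\end{lemma}

\begin{proof}
For each subvariety $W\subset\pi^{-1}(Z)$ we shall find a proper analytic subset $W'\subset W$ and a number $\ep_W>0$ such that, for $0<\ep\le\ep_W$, the class $\alpha_\ep$ is big on every subvariety of $W$ not contained in $W'$. This suffices: apply it to the components of $\pi^{-1}(Z)$, then to those of the resulting sets $W'$, and so on. The process is finite, and we take the least of the $\ep_W$.

Let $b\colon\tilde B\to B=\pi(W)$ be a resolution. By Theorem~\ref{reg.t}, the class $b^*\alpha$ contains a $(1,1)$-current $T\ge\kappa\,b^*\omega_X$, with $\kappa>0$, whose local potentials are smooth outside a proper analytic subset. (If $B$ is a point, take $T=0$.) Choose a resolution $h\colon\tilde W\to W$ such that $\pi h=bq$ for a surjection $q\colon\tilde W\to\tilde B$. For $0<\ep\le\kappa\ep_0$, the class $h^*\alpha_\ep$ contains the current
\[
q^*T-\ep h^*\Theta\ge(\ep/\ep_0)\,h^*\omega_M .
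\]
Let $W'$ be the image under $h$ of the union of its exceptional locus and the preimage under $q$ of the singular set of $T$. A subvariety $V\not\subset W'$ of $W$ has a resolution $g\colon\tilde V\to V$ which factors through $\tilde W$. The current above can be pulled back to $\tilde V$, where it dominates the big form $(\ep/\ep_0)g^*\omega_M$. Thus $\alpha_\ep$ is big on $V$.
\end{proof}

We prove (1) by induction on $n$, the case $n=0$ being empty. By the lemma and Proposition~\ref{construct.p}, some $\alpha_\ep$ is represented by a $(\delta_n/2)$-pinched form on an open neighborhood $U_0$ of $\pi^{-1}(Z)$. By induction, (1) holds for an open neighborhood $U_1$ of $Z\cap\Sing X$ in $\Sing X$. Let $U$ be the complement of the closed sets $\pi(M\setminus U_0)$ and $\Sing X\setminus U_1$.

Let $V\subset U$ be a subvariety. If $V\subset\Sing X$, then $V\subset U_1$ and we are done. Otherwise its strict transform is a subvariety of $U_0$ not contained in $E$. Let $g\colon\tilde V\to M$ be a resolution of that subvariety by blowing up. By~(\ref{restrict.e}), $\tilde V$ carries a $\delta_n$-pinched form in the class
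\[
g^*\pi^*\alpha-\ep[g^*E]-\ep'[E'],
\]
where $\ep'>0$ and the divisors $g^*E$ and $E'$ are effective. Theorem~\ref{pinch.t} shows that $\tilde V$ is K\"ahler and that the $(1,1)$-component of this class is a K\"ahler class. Hence the $(1,1)$-component of $g^*\pi^*\alpha$ is big.

For (2) we may assume that $V$ is connected and of positive dimension. By (1) it lies in $\cC$, so it satisfies the $\partial\db$-lemma and has a Hodge decomposition~\cite[\S5]{DGMS}. Let $\chi$ be a closed real $(1,1)$-form representing the $(1,1)$-component of $\alpha|_V$. Hodge decompositions are compatible with pullback. Thus (1) and the $\partial\db$-lemma on K\"ahler resolutions show that $\chi$ is big on every subvariety of $V$. By Proposition~\ref{paun.p} it is ample.
\end{proof}

\begin{corollary}\label{fibers.c}
Let $f\colon X\to S$ be a proper morphism of complex spaces, and let $s_0\in S$. Suppose that $X_{s_0}$ carries a positive class; this holds, for example, if $X_{s_0}$ is projective or K\"ahler. Then for all $s$ near $s_0$, the fiber $X_s$ belongs to $\cC$, and it is K\"ahler if it is smooth.
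\end{corollary}

\begin{proof}
Extend the class to a neighborhood of $Z=X_{s_0}$, and let $U$ be given by Theorem~\ref{stability.t}. Since $f$ is proper, $U$ contains $X_s$ for all $s$ near $s_0$.
\end{proof}

\section{Normal crossings}\label{nc.s}

\subsection{Matching K\"ahler classes}

Say that a compact complex space $Z$ has \emph{smooth strata} if its irreducible components $Z_i$ and all their intersections $Z_{ij},Z_{ijk},\dots$ are manifolds. This covers simple normal crossing spaces, and the fibers of strictly semistable morphisms over a base of any dimension. A \emph{matching system} on $Z$ is a collection of K\"ahler classes $\alpha_i\in H^2(Z_i,\br)$ such that $\alpha_i$ and $\alpha_j$ have the same restriction to $Z_{ij}$.

\begin{proposition}\label{match.p}
A space with smooth strata carries a positive class if and only if it has a matching system.
\end{proposition}

\begin{proof}
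Suppose that $\alpha$ is positive. Each $Z_i$ of positive dimension carries a K\"ahler current, so it lies in $\cC$~\cite[Theorem 3.4]{DP}, and so do the resolutions of its subvarieties. By the $\partial\db$-lemma, a closed $(1,1)$-form representing $\alpha|_{Z_i}$ is big on every subvariety of $Z_i$. It is therefore ample by Proposition~\ref{paun.p}.

Conversely, let $\omega_i$ be K\"ahler forms representing a matching system. On $Z_{ij}$ we can write $\omega_j-\omega_i=dd^cu_{ij}$, with $u_{ji}=-u_{ij}$. The function $u_{ij}+u_{jk}+u_{ki}$ is pluriharmonic on the compact manifold $Z_{ijk}$, hence locally constant. Thus $(\omega_i,d^cu_{ij},0)$ is a cocycle in the \v Cech--de Rham complex of the closed cover $\{Z_i\}$, which computes $H^*(Z,\br)$. Its class restricts to $\alpha_i$ on $Z_i$, and is positive by Remark~\ref{positive.r}.
\end{proof}

\begin{corollary}
Let $f\colon X\to S$ be a proper morphism of complex spaces. Suppose that $X_{s_0}$ has smooth strata and a matching system. Then every fiber near $s_0$ which has smooth strata also has a matching system. In particular, the smooth fibers near $s_0$ are K\"ahler.
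\end{corollary}

\begin{proof}
Apply Theorem~\ref{stability.t} to an extension $\alpha$ of the class given by Proposition~\ref{match.p}. On each component of such a fiber, the $(1,1)$-component of $\alpha$ is a K\"ahler class. These classes match because Hodge decompositions are compatible with restriction.
\end{proof}

\subsection{Tetrahedra}

We end with an example in which a matching system exists although the space is not K\"ahler. Let $Z_0,\dots,Z_3$ be the coordinate planes of $\bp^3$, and let $t\in\bc^*$. Glue these planes along their six lines of intersection as they are glued in $\bp^3$, except on the line $Z_{01}$. There, in the coordinate $z=x_2/x_3$, identify the point $z$ of $Z_0$ with the point $tz$ of $Z_1$. The result is a simple normal crossing surface $Z(t)$, on which the hyperplane classes form a matching system.

\begin{proposition}
If $|t|\ne1$, the surface $Z(t)$ is not K\"ahler.
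\end{proposition}

\begin{proof}
A K\"ahler form would have the same degree on the four planes. After scaling, its restriction to $Z_k$ would be $dd^c(\log|x|^2+u_k)$ for a smooth function $u_k$. On each of the five ordinary lines, $u_k-u_l$ is then a constant $c_{kl}$. Evaluation at the points $Z_{023}$ and $Z_{123}$ gives $c_{02}+c_{21}=c_{03}+c_{31}$. Hence $u_0-u_1$ takes the same value at $Z_{012}$ and at $Z_{013}$, that is, at $z=0$ and at $z=\infty$. On the other hand, the function
\[
u_0(z)-u_1(tz)+\log\frac{1+|z|^2}{1+|tz|^2}
\]
is bounded and harmonic on $\bc$, and so is constant. Comparing its values at $0$ and $\infty$, we find that $|t|=1$.
\end{proof}

Since $Z(1)$ is projective, the example also shows that the singular fibers in Corollary~\ref{fibers.c} need not be K\"ahler.

\end{document}
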